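\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Hb}{\bar H}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\allowdisplaybreaks

\begin{document}
\title{Nonlinear stability of inflation through its exit, and the number of e-folds needed to solve the flatness and horizon problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inflation is modelled by the Einstein equations coupled to a scalar field which rolls slowly down its potential for $N$ e-folds and then oscillates about the minimum. The nonlinear stability theorems available for inflationary models concern acceleration that never ends. The passage through the end of inflation is treated in cosmology by means of the \emph{separate universe hypothesis}. We prove this hypothesis, without symmetry, for a class of potentials $\Lambda+W(\phi)$ which includes the quadratic and the Starobinsky models. The data must be close to de Sitter data on one ball slightly larger than the Hubble radius, and the closeness required is \emph{independent of $N$ and $\Lambda$}. For any fixed $\beta>0$, the solution inflates, exits inflation, and stays locally flat, homogeneous and isotropic until the time $e^{(3-\beta)N}$. It does so for all time if $\Lambda\ge e^{-(6-2\beta)N}$. The exponents $3$ and $6$ are sharp. The proof measures derivatives on a slowly shrinking ball, and interpolates between an almost lossless estimate for one derivative and a crude estimate for many.
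\end{abstract}

\section{Introduction}
Inflation \cite{Star,Guth,Linde} is the standard explanation of why the universe is so nearly flat, homogeneous and isotropic. In its simplest form, and in units with $8\pi G=c=1$, it is governed by the Einstein--scalar field system
\begin{equation}\label{ES}
\Ric_g=d\phi\otimes d\phi+V(\phi)g,\qquad \Box_g\phi=V'(\phi).
\end{equation}
For a spatially flat Friedmann (FLRW) metric with scale factor $a(t)$ and $H=\dot a/a$, this reduces to
\begin{equation}\label{FLRW}
\ddot\phi+3H\dot\phi+V'(\phi)=0,\qquad 3H^2=\tfrac12\dot\phi^2+V(\phi).
\end{equation}
Suppose that $\phi$ starts high on a gently sloping potential whose minimum is zero. Then $a$ grows by a large factor $e^N$, and the comoving Hubble radius $1/(aH)$ shrinks by about the same factor. Afterwards $\phi$ oscillates, the expansion decelerates, and $1/(aH)$ grows like $t^{1/3}$. It regains its initial value at $t\approx e^{3N}$. The usual conclusion is that the initial curvature and inhomogeneity cannot be noticed before that time.

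This reasoning presupposes that each Hubble-sized region of an inhomogeneous solution keeps following \eqref{FLRW}. Our goal is to derive that statement from \eqref{ES}, with hypotheses that do not deteriorate as $N\to\infty$. Uniformity in $N$ is the substance of the problem. Cauchy stability gives the conclusion for data whose smallness depends on $N$, but such fine tuning is what inflation is supposed to remove.

There are two obstacles. A small fixed change of $\phi$ changes the number of e-folds by an amount which is unbounded in $N$, so the solution stays near no single FLRW metric. Moreover, after the exit the expansion is that of dust, and perturbations of short wavelength can grow.

\subsection{The model and related literature}
We take $V=\Lambda+W$, where $\Lambda\ge0$ is a constant and $W\in C^\infty(\mathbb R)$ satisfies
\begin{itemize}
\item[(W1)] $W(0)=0$, $W''(0)=1$, and $\phi W'(\phi)>0$ for $\phi\ne0$;
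\item[(W2)] $W'/W\to0$ as $\phi\to+\infty$, and $|W^{(j)}|\le C_jW'$ on $[1,\infty)$ for every $j\ge2$.
\end{itemize}
The condition $W''(0)=1$ fixes the unit of time. The slow-roll number of e-folds is
\[
N(\phi_0)=\int_1^{\phi_0}\frac{W}{W'}\,d\phi\qquad(\phi_0\ge1).
\]
Examples are $W=\frac12\phi^2$, with $N\sim\phi_0^2/4$, and the Starobinsky potential $W=\frac34(1-e^{-\sqrt{2/3}\,\phi})^2$, with $N\sim\frac34e^{\sqrt{2/3}\,\phi_0}$.

Initial data consist of a Riemannian metric $h$ on a $3$-manifold, the second fundamental form $k$, the field $\phi$, and its normal derivative $\pi$. All data are smooth. Let $H=\frac13\operatorname{tr}k$, which is positive for expansion, let $\sigma$ be the trace-free part of $k$, and let $D$ be the connection of $h$. The data are assumed to satisfy the constraints
\begin{equation}\label{con}
3H^2=\tfrac12\pi^2+V(\phi)+\tfrac12\big(|\sigma|^2+|D\phi|^2-\Scal_h\big),\qquad
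\operatorname{div}\sigma-2DH=\pi D\phi .
\end{equation}

\noindent\textbf{Notation:} $B_r$ is the closed ball $|x|\le r$ in $\mathbb R^3$, $\|\cdot\|_s$ is the $L^2$ Sobolev norm of order $s$, and $I$ is the identity matrix. A solution is in \emph{Gaussian form} if $g=-dt^2+h(t)$. A bar denotes evaluation on the central geodesic $x=0$, and
\[
H_0=\Hb(0),\qquad \phi_0=\bar\phi(0),\qquad n(t)=\int_0^t\Hb,\qquad a=e^n,\qquad \lambda=\frac{H_0}{a\Hb}.
\]
Thus $\lambda$ is the comoving Hubble radius, normalized by $\lambda(0)=1$. We also use $n$ as a time variable, with $\pa_n=\Hb^{-1}\pa_t$. A \emph{cone} is a region $\{0\le t\le t_0,\ |x|\le r(t)\}$, with $r>0$, on which $-\dot r$ exceeds the coordinate speed of light.

\begin{definition}
Data on a coordinate ball $B_R$ form an \emph{$(R,s,\delta)$-patch} if $H_0>0$ and the coordinate components satisfy
\[
\|H_0^2h-I\|_{s+1}+\|H_0k-I\|_{s}+\|\phi-\phi_0\|_{s+1}+\|\pi/H_0\|_{s}\le\delta .
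\]
\end{definition}
For $\delta=0$ this is a ball of $R$ Hubble radii in a flat slice of de Sitter space. No relation between $\delta$ and the slope of the potential is imposed.

For the homogeneous problem the picture described above goes back to \cite{BGZK}, and rigorous treatments of the massive field are given in \cite{Ren07,AU}. Rendall's survey \cite[Sections 4 and 5]{Ren04} compares the mathematical results with the flatness and horizon problems. It points to potentials with a zero minimum, for which the acceleration stops, as the less tractable case.

Without symmetry, Friedrich \cite{Fri} proved the stability of de Sitter space. Ringstr\"om \cite{Rin08} proved future stability for \eqref{ES} when $\phi$ starts near a positive nondegenerate minimum of $V$, and he localized this result to a ball. Exponential potentials with everlasting acceleration are treated in \cite{HR,Rin09}; see also \cite{AMV,Fou}. For decelerated expansion, Bernhardt \cite{Ber} proved stability for exponential potentials with $a=t^p$, $2/3<p<1$; see also \cite{BFW} on Einstein--de Sitter universes. These theorems concern a single asymptotic regime. For our potentials, \cite{Rin08} applies only when $\Lambda>0$ and the energy of the field has already fallen far below $\Lambda$. The mean curvature flow approach \cite{KS,WS} allows large data, and in \cite{WS} it gives exponential volume growth. That result assumes two-dimensional symmetry orbits and a potential bounded between positive constants.

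In cosmology, nonlinear perturbations are followed through the exit by the gradient expansion and the $\delta N$ formalism \cite{SB,WMLL,LMS}. That the spacetime is locally FLRW throughout the super-horizon era is an explicit assumption of \cite[Section II.B]{LMS}. Whether the oscillations amplify long waves has been studied in linear perturbation theory \cite{KH,FB}. We know of no earlier nonlinear theorem without symmetry which follows a solution through the exit uniformly in $N$.

Several tools below have earlier sources. The symmetric hyperbolic form of the equations in a parallel frame is a variant of that of Fournodavlos and Smulevici \cite{FS}. Combining low-order ODE estimates with lossy high-order energy estimates by interpolation is a method from big bang formation \cite{FRS}. The corrected energies of Section \ref{sODE} are a form of averaging, as in \cite{Ren07}. The $a^{-3}$ decay of the defect in the momentum constraint, used in Section \ref{sSU}, is known from the $\delta N$ literature \cite{SKF}. All the estimates we need are proved here.

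\subsection{Main results}
Our first result gives existence and estimates with constants independent of $N$ and $\Lambda$.

\begin{theorem}\label{T1}
Let $W$ satisfy \emph{(W1)} and \emph{(W2)}, and let $R>1$ and $0<\beta<1$. There are an integer $s$ and positive constants $\delta,\Lambda_0,N_0,C$, depending only on $W,R,\beta$, with the following property. Let $0\le\Lambda\le\Lambda_0$, and let the data form an $(R,s,\delta)$-patch with $\phi_0\ge1$ and $N=N(\phi_0)\ge N_0$. Put
\[
T=\infty\quad\text{if }\Lambda\ge e^{-(6-2\beta)N},\qquad T=e^{(3-\beta)N}\quad\text{otherwise}.
\]
Then \eqref{ES} has a unique smooth solution in Gaussian form with these data on a region $\{0\le t<T,\ |x|\le r(t)\}$ with spacelike lateral boundary. Here $r(0)=R$, $C^{-1}\le r\,a^{\beta/100}\le C$ and $\Hb>0$. Moreover:
\begin{enumerate}
\item[\emph{a)}] \emph{\textbf{[Inflation and exit]}} There are times $t_1<t_2\le CN$ with $t_2-t_1\le C$ and $|n(t_1)-N|\le\beta N$ such that $|\pa_t\Hb|\le\beta\Hb^2$ on $[0,t_1]$. For $t\ge t_2$, with $b=a/a(t_2)$,
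\[
C^{-1}\big(\Lambda+b^{-3-\beta}\big)\le\Hb^2\le C\big(\Lambda+b^{-3+\beta}\big).
\]
\item[\emph{b)}] \emph{\textbf{[Flatness, homogeneity and isotropy]}} We have $\lambda\le a^{-\beta/20}$, so that $\mu:=\lambda/r\le Ca^{-\beta/25}$. Throughout the region,
\[
|\Ric_h|+|D\phi|^2+|D^2\phi|\le C\delta\mu^2\Hb^2,\qquad |Dk|+|D\pi|\le C\delta\mu\Hb^2,\qquad |\bar\sigma|\le C\delta\mu^2\Hb .
\]
The radius of the slice $B_{r(t)}$ is comparable to $1/\mu$ Hubble radii. The quantities $H/\Hb$, $\pi/\Hb$ and $H_0^2a^{-2}h$ vary across it by at most $C\delta a^{-\beta/400}$.
\item[\emph{c)}] \emph{\textbf{[Late times]}} If $T=\infty$, then $\bar\phi\to0$, $\bar\pi\to0$ and $3\Hb^2\to\Lambda$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

The second result is the separate universe approximation. Its error is of the order $\lambda^2$ predicted by the gradient expansion, up to a small power of $a$.

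\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, let $0\le t_*<t_f<T$, and suppose that
\[
\Theta:=a(t_f)^{\beta/25}\max_{[t_*,t_f]}\lambda^2\le1 .
\]
Let $(\phi^\circ,a^\circ)$ be the expanding solution of \eqref{FLRW} with $\phi^\circ=\bar\phi$, $\dot\phi^\circ=\bar\pi$ and $a^\circ=1$ at $t_*$. Then on $[t_*,t_f]$,
\[
|\bar\pi-\dot\phi^\circ|+(1+\Hb)|\bar\phi-\phi^\circ|+|\Hb-H^\circ|\le C\delta\Theta\Hb,\qquad
e^{-C\delta\Theta}\,\bar h(t_*)\le\frac{\bar h(t)}{a^\circ(t)^2}\le e^{C\delta\Theta}\,\bar h(t_*).
\]
If $\beta N\le n(t_*)<n(t_f)\le4N$, then $\Theta\le e^{-\beta N/10}$.
\end{theorem}
The estimate for $\bar h$ says that the local number of e-folds can be computed from \eqref{FLRW}. This is the premise of the $\delta N$ formalism, stated on slices of constant proper time.

The third result shows that, to leading order, $\frac16\log(1/\Lambda)$ e-folds are sufficient and in general necessary for an inflating region to keep expanding forever.

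\begin{theorem}\label{T3}
Let $W,R,\beta$ be as in Theorem \ref{T1}.
\begin{enumerate}
\item[\emph{a)}] \emph{\textbf{[Completeness]}} Consider data on a closed $3$-manifold $\Sigma$. Suppose that every point is the centre of a patch to which Theorem \ref{T1} applies with $T=\infty$. Then the maximal globally hyperbolic development is future causally geodesically complete, and \emph{a)--c)} of Theorem \ref{T1} hold along every geodesic normal to $\Sigma$.
\item[\emph{b)}] \emph{\textbf{[Sharpness]}} Let $s$ and $\delta>0$ be arbitrary. For all large $\phi_0$ and all $0\le\Lambda\le e^{-(6+2\beta)N}$ there are data on $S^3$ with $\phi\equiv\phi_0$, every point of which is the centre of an $(R,s,\delta)$-patch, for which $H$ becomes negative before the time $e^{(3+\beta)N}$.
\end{enumerate}
\end{theorem}
Data as in a) exist on every closed $\Sigma$. Take a metric $h_1$ of constant scalar curvature and put $h=(L/H_0)^2h_1$, $k=H_0h$, $\phi=\phi_0$ and $\pi=0$. Here $L$ and $\phi_0$ are large, and $H_0$ is determined by \eqref{con}.

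Finally, the smallness assumption can be replaced by a cosmic no-hair property of the problem with constant potential.

\begin{corollary}\label{Cor}
Let $s,\delta,\Lambda_0$ be as in Theorem \ref{T1}. Fix a smooth solution of \eqref{ES} with $V\equiv3$, in Gaussian form on a cone whose top slice contains an $(R,s,\delta/2)$-patch. There is $\delta'>0$ with the following property. Let $\Lambda\le\Lambda_0$, $\phi_*\ge1/\delta'$ and $3H_*^2=\Lambda+W(\phi_*)$. Take data for the potential $\Lambda+W$ such that $(H_*^2h,H_*k,\phi-\phi_*,\pi/H_*)$ is within $\delta'$ of the data of the fixed solution in $\|\cdot\|_{s+3}$. Then their development contains a patch to which Theorem \ref{T1} applies.
\end{corollary}
For example, the fixed solution can be any expanding Bianchi I solution, since there $\sigma$ and $\pi$ decay like $a^{-3}$. Thus arbitrarily large initial shear and kinetic energy are allowed when the spatial gradients are small.

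\begin{remark}
The constants, including $s$, degenerate as $\beta\to0$, and we do not describe horizon re-entry itself. The field is not coupled to other matter. Whether inflation starts from general large inhomogeneities is a separate question, which is studied numerically in \cite{EKLS,SGRSS} and is not decided here.
\end{remark}

Throughout the proofs $\eta=\beta/100$. Constants implied by $O(\cdot)$ depend only on $W$. Constants $K$ may also depend on $R$ and $\beta$, but \emph{not on $s$}. Constants $C$ may depend on $s$ as well. The parameters are chosen in the order $\kappa$; $\eps_1$ and $\Lambda_0$; $s$; $\eps$; $\delta$; $N_0$.

\section{Inflation and its end along one geodesic}\label{sODE}
In this section $\phi$, $\pi$ and $H>0$ are functions of $t\in[0,t_b]$ alone. We put $n=\int_0^tH$, $\nu=(1+H^2)^{1/2}$ and $\rho=\frac12\pi^2+W(\phi)$. We assume that $\phi(0)=\phi_0$ and that \eqref{FLRW} holds with errors:
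\begin{gather}
\dot\phi=\pi,\quad \dot\pi=-3H\pi-V'(\phi)+f_3\frac{H^3}{\nu},\quad 3H^2=\rho+\Lambda+f_1H^2,\quad \dot H=-\tfrac12\pi^2+f_2H^2,\label{ode}\\
|f_1|+|f_2|\le\eps_1,\qquad \max\{f_2,|f_3|\}\le\eps_1e^{-2\eta n},\qquad |\pi(0)|\le\eps_1H(0).\label{err}
\end{gather}
For two times $\tau\le t$ we write $m=n(\tau)$ and $n=n(t)$.

\begin{lemma}\label{L1}
Let $\kappa>0$ be sufficiently small in terms of $W$ and $\eta$. There are $\eps_1,\Lambda_0,K>0$, depending on $\kappa$, such that the following holds for $\Lambda\le\Lambda_0$ and large $N$. The interval $[0,t_b]$ consists of at most three consecutive epochs, separated by times $t_1<t_2$.
\begin{enumerate}
\item[\emph{(I)}] In the first, $2\le\phi\le\phi_0+1$, $|\pi|\le2\kappa H$, $|\dot H|\le\kappa H^2$, $V''(\phi)=O(\kappa H^2)$, $H\ge1/K$ and $n\le2N$.
\item[\emph{(II)}] The second lasts at most $K$. In it, $|\phi|+|\pi|+H+1/H\le K$ and $|n-N|\le\eta N$. If it is reached, then $H(0)\le e^{\eta N}$.
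\item[\emph{(III)}] The third begins with $\rho=\kappa^2$. In it, $H\le2\kappa$, $|\phi|+|\pi|=O(H)$ and
\[
\rho\le K\big(e^{-(3-\eta)(n-n(t_2))}+\Lambda e^{-2\eta n}\big).
\]
\end{enumerate}
On the whole interval,
\begin{gather}
|\dot H|\le4H^2,\qquad K^{-1}e^{-(3/2+\eta/8)(n-m)}\le H(t)/H(\tau)\le2,\label{Hlaw}\\
|V''(\phi)-\nu^2|\le K\nu H,\qquad |V^{(j)}(\phi+z)|\le K_j\nu^2\quad(|z|\le1,\ j\ge2).\label{Vb}
\end{gather}
\end{lemma}

\begin{proof}
We take $\eps_1,\Lambda_0\le\kappa^2$. The bounds $|\dot H|\le4H^2$ and $H(t)\le2H(\tau)$ follow directly from \eqref{ode} and \eqref{err}.

\emph{Epoch I.} Fix $\phi_1\ge2$ such that $W'/W\le\kappa$ on $[\phi_1-1,\infty)$, and let $t_1$ be the first time at which $\phi=\phi_1$. On that half-line $\theta=V'/V$ satisfies $0<\theta\le\kappa$, and (W2) gives $\theta'=O(\theta)$ and $V''=O(\kappa V)$. The function $y=\pi/H=\pa_n\phi$ solves
\[
\pa_ny=-b_1y-b_2\theta(\phi)+f_3H/\nu,\qquad b_1=3-\tfrac12y^2+f_2,\quad b_2=3-\tfrac12y^2-f_1 .
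\]
Hence $|y|$ cannot reach $2\kappa$. It follows that $b_1,b_2=3+O(\kappa^2)$ and $|\dot H|\le\kappa H^2$.

Write $y=y_1+y_2$, where $\pa_ny_1=-b_1y_1+f_3H/\nu$ and $y_1(0)=y(0)$. Then $y_1=O(\eps_1e^{-2\eta n})$. Since $\pa_n\log\theta(\phi)=O(\kappa)$,
\[
y_2=-\int_0^ne^{-\int_m^nb_1}\,b_2\,\theta(\phi)\,dm=-\theta(\phi(n))\big(1+O(\kappa+e^{-2n})\big),\qquad y_2\le0 .
\]
The function $\psi=\phi-\int_0^ny_1$ is therefore nonincreasing, and $|\psi-\phi|\le\kappa$. In particular $\phi\le\phi_0+1$. Also $\pa_nN(\psi)=-1+O(\kappa+e^{-2n})$, so
\[
N(\psi)=N-n+O(\kappa n+1).
\]
As $N(\psi)\ge0$, we get $n\le2N$. At $t_1$ we get $|n-N|\le O(\kappa N)+K$. Finally $H(0)\le H(t_1)e^{2\kappa N}\le e^{\eta N}$.

\emph{Epoch II.} Consider first the exact system $\dot\phi=\pi$, $\dot\pi=-\sqrt{3\rho}\,\pi-W'(\phi)$. Since $\dot\rho=-\sqrt{3\rho}\,\pi^2$, the velocity $\pi$ is bounded. Where $|\phi|\ge1$ the friction coefficient is at least some $c>0$. An outward motion in that region therefore covers a distance at most $\sup|\pi|/c$. By (W1), an inward motion cannot turn outward there. So every orbit is bounded, and it tends to the origin by LaSalle's principle.

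Take $16\kappa^2<\min W(\pm1)$. The open set $\{|\phi|<1,\ \rho<\kappa^2/2\}$ is forward invariant. By compactness, all orbits starting from $\{\phi=\phi_1,\ \pi^2\le W(\phi_1)\}$ lie in this set after a fixed time. On bounded sets, \eqref{ode} differs from the exact system by terms which tend to zero with $\eps_1$ and $\Lambda_0$. For small $\eps_1$ and $\Lambda_0$, our solution therefore stays bounded and enters $\{|\phi|\le1,\ \rho\le\kappa^2\}$ within a time $K$. Let $t_2$ be the time of entry. On $[t_1,t_2]$ we have $\rho\ge\kappa^2$, and (II) follows.

\emph{Epoch III.} Here $H\le2H(t_2)\le2\kappa$ and $\rho\le4H^2<\min W(\pm1)$. Thus $|\phi|<1$ and $\phi^2+\pi^2=O(\rho)=O(H^2)$. Put
\begin{equation}\label{G}
\mathcal G=\rho+\tfrac32H\phi\pi=(1+O(\kappa))\rho .
\end{equation}
Using $\phi W'=2W+O(|\phi|^3)$, we find $\dot{\mathcal G}=-3H\rho+O(H^2\rho+|f_3|H^3\sqrt\rho)$. Since $H^2$ is comparable to $\mathcal G+\Lambda$, this gives
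\[
\pa_n\mathcal G=-(3+O(\kappa))\mathcal G+O(\kappa\Lambda e^{-2\eta n}).
\]
The bound on $\rho$ follows. We also get $\pa_n\log(\mathcal G+\Lambda)\ge-3-O(\kappa)$. Together with (I) and (II), this proves the lower bound in \eqref{Hlaw}.

The bounds \eqref{Vb} follow from (W2) in epoch I and from compactness in epoch II. In epoch III they follow from $W''(\phi)=1+O(H)$ and $|\phi|<1$.
\end{proof}

The next lemma says that long waves are not amplified at any significant rate, either during the slow roll or by the oscillations.

\begin{lemma}\label{L2}
In the setting of Lemma \ref{L1}, every solution of
\begin{equation}\label{lin}
\dot u=v,\qquad \dot v=-3Hv+\big(\tfrac32\pi^2-V''(\phi)\big)u
\end{equation}
satisfies
\[
\frac{|v|+\nu|u|}{H}(t)\le Ke^{\eta(n-m)/4}\,\frac{|v|+\nu|u|}{H}(\tau)\qquad(\tau\le t).
\]
\end{lemma}
\begin{proof}
It suffices to treat each epoch separately. Epoch II has bounded length and bounded coefficients.

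In epoch I we have $1\le\nu/H\le K$. With $w=v/H$,
\[
\pa_nu=w,\qquad \pa_nw=-3w+O(\kappa)(|u|+|w|).
\]
Hence $|u+w/3|+|w|$ grows at most like $e^{O(\kappa)(n-m)}$.

In epoch III put $c_3=W'''(0)$. Then
\[
\dot v=-3Hv-u-c_3\phi u+O(H^2|u|),\qquad \dot\pi=-\phi+O(H^2).
\]
Up to errors $O(H^2(u^2+v^2))$, we have
\[
\frac{d}{dt}(u^2+v^2)\simeq-6Hv^2-2c_3\phi uv,\qquad
\frac{d}{dt}(Huv)\simeq H(v^2-u^2),\qquad
\frac{d}{dt}(\phi u^2-\phi v^2+\pi uv)\simeq3\phi uv .
\]
Define
\[
\mathcal F=u^2+v^2+3Huv+\tfrac23c_3(\phi u^2-\phi v^2+\pi uv).
\]
Then $\mathcal F=(1+O(\kappa))(u^2+v^2)$ and $\pa_n\mathcal F=-(3+O(\kappa))\mathcal F$. So $|u|+|v|$ decays at least like $e^{-(3/2-\eta/8)(n-m)}$. Now divide by $H$ and use \eqref{Hlaw}.
\end{proof}

\section{Uniform (in $N$ and $\Lambda$) estimates -- proof of Theorem \ref{T1}}
Let $e_i=E_i^b\pa_b$ be the orthonormal frame of $h(t)$ obtained by parallel transport along $\pa_t$ from $E(0)=h(0)^{-1/2}$. From now on tensors are expressed in this frame. Put
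\[
p_i=e_i\phi,\qquad \omega_{il}=\tfrac12\epsilon_{ljq}\,h(D_{e_i}e_j,e_q),\qquad U=(k,\omega,\pi,p).
\]
The standard evolution equations are $\pa_t\phi=\pi$ and
\begin{equation}\label{ADM}
\pa_tE=-kE,\qquad \pa_tk=-3Hk-\Ric_h+p\otimes p+VI,\qquad \pa_t\pi=-3H\pi-V'(\phi)+\Delta_h\phi .
\end{equation}
Together with \eqref{con}, they give
\begin{equation}\label{Hs}
\pa_tH=-\tfrac12\pi^2-\tfrac12|\sigma|^2+\tfrac16(\Scal_h-|p|^2),\qquad
\pa_t\sigma=-3H\sigma+(p\otimes p-\Ric_h)^{\rm tf},
\end{equation}
where tf denotes the trace-free part. By Lemma \ref{LA1} in the appendix we also have
\begin{equation}\label{SH}
\pa_tU=A^ie_iU+Q(U,U)-(0,0,V'(\phi),0).
\end{equation}
Here the $A^i$ are constant symmetric matrices with $|\xi_iA^i|\le|\xi|$ in operator norm, and $Q$ is a constant symmetric bilinear map.

Put $R_0=R^{1/3}$ and $R_2=R-R_0^2$, and define
\[
r=R_0^2e^{-n}+R_2e^{-\eta n},\qquad \lambda_*=R_0e^{-n}+c_1e^{-2\eta n},\qquad c_1=\eta R_2/R_0 .
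\]
Then $\pa_nr\le-\eta r$ and $R_0\lambda_*\le-\pa_nr$. In addition to the requirements of Section \ref{sODE}, we take $\kappa$ so small that
\begin{equation}\label{kap}
e^{-n/2}<c_1e^{-2\eta n}\quad\text{for }n\ge\kappa^{-1}\log R_0 .
\end{equation}
With $\nu=(1+\Hb^2)^{1/2}$, the normalized unknowns and their seminorms are
\[
F=\frac{aE}{H_0},\qquad Z=\Big(\frac U\Hb,\frac{\nu\phi}\Hb,F\Big),\qquad
[f]_j^2=r^{2j-3}\sum_{|\alpha|=j}\int_{B_r}|\pa^\alpha f|^2dx,\qquad X=\sum_{j=1}^s[Z]_j .
\]
Note that $E=\lambda\Hb F$. By \eqref{con}, $H_0^2$ is comparable to $V(\phi_0)\ge W(1)$. Hence, at $t=0$,
\[
X+|\bar F-I|+(|\bar\sigma|+|\bar\pi|)/H_0\le C\delta .
\]
We work with a smooth solution on $\{0\le t\le t_b,\ |x|\le r\}$, where $t_b<T$, which satisfies
\begin{equation}\label{B}
\Hb>0,\qquad X\le\eps,\qquad |\bar F-I|\le\eps,\qquad |\bar\sigma|\le\eps\Hb,\qquad \lambda\le\lambda_* .
\end{equation}
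Put $\mathfrak e=(\eps+\mu^2)X$. The proof has five steps.

\begin{enumerate}
\item[\bf Step 1:] The central values satisfy \eqref{ode} and \eqref{err}, and the region is a cone.
\item[\bf Step 2:] For large $s$, the shrinking of the ball outweighs the growth of the energy:
\begin{equation}\label{top}
[Z]_s\le C\delta e^{-n}+C\int_0^ne^{-(n-m)}X^2\,dm .
\end{equation}
\item[\bf Step 3:] Let $Z'=(k/\Hb,\pi/\Hb,\nu\phi/\Hb,F)$. Integration along the normal geodesics gives
\begin{equation}\label{low}
[Z']_1\le C\eps X+C\delta e^{-\eta n/2}+C\int_0^ne^{-\eta(n-m)/2}\,\mathfrak e\,dm .
\end{equation}
\item[\bf Step 4:] Interpolation between these two estimates gives
\begin{equation}\label{X}
X\le C\delta e^{-\eta n/4}.
\end{equation}
\item[\bf Step 5:] The inequalities \eqref{B} hold strictly, and the solution continues up to $T$.
\end{enumerate}

\begin{proof}[Proof of Step 1]
By \eqref{B}, $\mu\le Ke^{-\eta n}$. We shall have $s\ge5$. The Sobolev inequality on the unit ball then gives, after rescaling,
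\begin{equation}\label{Sob}
|Z-\bar Z|+\sum_{j=1}^3r^j|\pa^jZ|\le CX\quad\text{on }B_r .
\end{equation}
In particular $|F-I|+|k/\Hb-I|\le C\eps$. The operator norm of $E$, which is the coordinate speed of light, is therefore less than $R_0\lambda\Hb\le-\dot r$.

By the Koszul formula, $\omega=\lambda\Hb\,\ell(F)\pa F$ with $\ell$ smooth near $I$. Also $p=\lambda\Hb F\pa\phi$. Schematically, $\Ric_h=E\pa\omega+\omega\omega$ and $D^2\phi=E\pa p+\omega p$. Hence, for $j=0,1$,
\begin{equation}\label{grad}
|\omega|+|p|\le C\mu X\Hb,\qquad
r^j\Big(|\pa^j\Ric_h|+|\pa^j(p\otimes p)|+\frac\nu\Hb|\pa^jD^2\phi|\Big)\le C\mu^2X\Hb^2 .
\end{equation}
By \eqref{con}, \eqref{ADM} and \eqref{Hs}, the central values satisfy \eqref{ode} with
\begin{equation}\label{fi}
|f_1|+|f_2|\le C\big(\mu^2X+|\bar\sigma|^2/\Hb^2\big),\qquad \max\{f_2,|f_3|\}\le C\mu^2X .
\end{equation}
For small $\eps$ and $\delta$ this implies \eqref{err}, so Lemmas \ref{L1} and \ref{L2} apply. It also follows that $|\bar U|\le10\Hb$.
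\end{proof}

\begin{proof}[Proof of Step 2]
Apply $\pa^\alpha$, with $|\alpha|=s$, to \eqref{SH}, to $\pa_t\phi=\pi$, and to $\pa_tF=-(k-\Hb I)F$. Expanding the nonlinear terms about the central values, we obtain
\[
\pa_n\pa^\alpha Z=\lambda F_i^b\mathcal A^i\pa_b\pa^\alpha Z+\mathcal M\,\pa^\alpha Z+\mathcal R_\alpha .
\]
Here $\mathcal A^i$ is $A^i$ extended by zero. The matrix $\mathcal M$ depends on neither $x$ nor $\alpha$. The remainder $\mathcal R_\alpha$ consists, up to sign, of
\begin{gather*}
\lambda A^i[\pa^\alpha,F_i^b]\pa_bU/\Hb,\qquad \Hb^{-2}\pa^\alpha Q(U-\bar U,U-\bar U),\qquad \Hb^{-1}\pa^\alpha\big((k-\bar k)(F-\bar F)\big),\\
\Hb^{-2}\pa^\alpha\big(V'(\phi)-V'(\bar\phi)-V''(\bar\phi)(\phi-\bar\phi)\big).
\end{gather*}
The product, commutator and composition estimates on the unit ball give $[\mathcal R_\alpha]_0\le CX^2$. For the last term we use \eqref{Vb} and the fact that the rescaled Sobolev norm of $\phi-\bar\phi$ is at most $CX\Hb/\nu$.

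Only two entries of $\mathcal M$ can be large. They couple $\pi/\Hb$ with $\nu\phi/\Hb$, and they equal $-V''(\bar\phi)/(\nu\Hb)$ and $\nu/\Hb$. Their sum is bounded by \eqref{Vb}. The other entries are bounded in terms of $\bar U/\Hb$, $\bar F$ and $\pa_t\Hb/\Hb^2$. Thus the symmetric part of $\mathcal M$ is bounded independently of $s$.

Multiply by $\pa^\alpha Z$ and integrate over $B_r$. The boundary term is nonpositive because the region is a cone. The term containing $\lambda\pa_bF_i^b$ contributes at most $CX[Z]_s^2$. Differentiating the weight $r^{2s-3}$ as well, we get
\[
\pa_n[Z]_s^2\le\big(K-(2s-3)\eta\big)[Z]_s^2+CX^2[Z]_s .
\]
We now fix $s\ge5$ with $(2s-3)\eta\ge K+2$, and \eqref{top} follows.
\end{proof}

\begin{proof}[Proof of Step 3]
Fix $x\in B_{r(t)}$. Then $x\in B_{r(\tau)}$ for all $\tau\le t$, and $r(t)\le e^{-\eta(n-m)}r(\tau)$. At the point $x$ put
\[
Y_1=r|\pa\sigma|/\Hb,\qquad Y_2=r(|\pa\pi|+\nu|\pa\phi|)/\Hb,\qquad Y_3=r|\pa F| .
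\]
Multiplying the second constraint in \eqref{con} by $E^{-1}$ gives $|2\pa H+\pi\pa\phi|\le C(|\pa\sigma|+|\pa F||\sigma|)$. Hence
\begin{equation}\label{mom}
r\big|\pa H+\tfrac12\bar\pi\pa\phi\big|\le C(Y_1+\eps X)\Hb,\qquad r|\pa k|\le C(Y_1+Y_2+\eps X)\Hb .
\end{equation}

Differentiate the equation for $\sigma$ in \eqref{Hs}. By \eqref{Sob} and \eqref{grad},
\[
r|\pa_t\pa\sigma+3\Hb\pa\sigma|\le C\mathfrak e\Hb^2.
\]
By \eqref{Hlaw}, $e^{-3(n-m)}\Hb(\tau)/\Hb(t)\le Ke^{-(n-m)}$. Therefore
\[
Y_1\le C\delta e^{-n}+C\int_0^ne^{-(n-m)}\mathfrak e\,dm .
\]

Next let $u=\pa_b\phi$ and $v=\pa_b\pi$. Then $\dot u=v$ and
\[
\dot v=-3Hv-3\pi\pa_bH-V''(\phi)u+\pa_b\Delta_h\phi .
\]
We replace $H$, $\pi$ and $V''(\phi)$ by their central values. For the last of these, \eqref{Vb} gives
\[
r|V''(\phi)-V''(\bar\phi)||u|\le C\nu^2(X\Hb/\nu)^2=CX^2\Hb^2.
\]
We then substitute for $\pa_bH$ from \eqref{mom}. It follows that $(u,v)$ solves \eqref{lin}, with a source in the second equation bounded by $C(Y_1+\mathfrak e)\Hb^2/r$. Lemma \ref{L2} and Duhamel's formula give
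\[
Y_2\le C\delta e^{-3\eta n/4}+C\int_0^ne^{-3\eta(n-m)/4}(Y_1+\mathfrak e)\,dm .
\]

Finally, $\pa_t\pa F=-(k-\Hb I)\pa F-(\pa k)F$. By \eqref{mom},
\[
Y_3\le C\delta e^{-\eta n}+C\int_0^ne^{-\eta(n-m)}(Y_1+Y_2+\mathfrak e)\,dm .
\]
Substitute these three inequalities into one another in order, take the supremum over $x$, and use \eqref{mom} for $\pa k$. This proves \eqref{low}.
\end{proof}

\begin{proof}[Proof of Step 4]
Interpolation on the unit ball gives $\sum_{j=1}^s[f]_j\le C([f]_1+[f]_s)$ for every $f$. By the formulas for $\omega$ and $p$ in Step 1,
\[
[(\omega,p)/\Hb]_1\le C([Z']_1+[Z']_2).
\]
Applying the interpolation first to $Z'$ and then to $Z$, we get $X\le C([Z']_1+[Z]_s)$. Insert \eqref{top} and \eqref{low}, and absorb the term $C\eps X$. This gives
\[
e^{\eta n/2}X\le C\delta+C\int_0^n(\eps+\mu^2)\,e^{\eta m/2}X\,dm ,
\]
with $C$ independent of $\eps$. Since $\int\mu^2\,dm\le K$, Gronwall's inequality yields \eqref{X} once $C\eps\le\eta/4$.
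\end{proof}

\begin{proof}[Proof of Step 5]
By \eqref{Hs}, \eqref{grad} and \eqref{X}, we have $|\pa_t(a^3\bar\sigma)|\le C\delta H_0^2a^{1+2\eta}$. We integrate in $n$, using $\Hb(\tau)\ge\Hb(t)/2$. This gives $a^3|\bar\sigma|\le C\delta H_0^2a^{1+2\eta}/\Hb$, and hence
\begin{equation}\label{shear}
|\bar\sigma|\le C\delta\mu^2\Hb .
\end{equation}
Since $\pa_t\bar F=-\bar\sigma\bar F$, we also get $|\bar F-I|\le C\delta$. For small $\delta$, the three conditions in \eqref{B} involving $\eps$ therefore hold with $\eps/2$.

It remains to bound $\lambda$. In epoch I, $\lambda\le e^{-(1-\kappa)n}$. This is less than $R_0e^{-n}$ when $\kappa n<\log R_0$, and less than $c_1e^{-2\eta n}$ otherwise, by \eqref{kap}. In epoch II, $\lambda\le Ke^{\eta N-n}\le e^{-n/2}<\lambda_*$ for large $N$.

In epoch III we have two lower bounds:
\[
\Hb\ge K^{-1}e^{-(3/2+\eta)(n-n(t_2))},\qquad \Hb\ge K^{-1}e^{-(3-\beta)N}.
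\]
The first comes from \eqref{Hlaw}. If $T=\infty$, the second follows from $4\Hb^2\ge\Lambda$. If $T<\infty$, it follows from $1/\Hb\le1/H_0+4T$. Take the geometric mean of the two bounds, with weight $\vartheta=(1-5\eta)/(3/2+\eta)$ on the first. Using $1-\vartheta\le\frac13+4\eta$, $n(t_2)\ge(1-\eta)N$ and $H_0\le e^{\eta N}$, we find
\[
\log\lambda+5\eta n\le\log K+\Big(\eta-(1-6\eta)+\big(\tfrac13+4\eta\big)(3-\beta)\Big)N\le\log K+\big(19\eta-\tfrac\beta3\big)N .
\]
Recall that $\beta=100\eta$. For large $N$ we have shown that
\begin{equation}\label{lam}
\lambda\le a^{-1/2}\quad(t\le t_2),\qquad \lambda\le a^{-5\eta}e^{-13\eta N}\quad(t\ge t_2),
\end{equation}
and that $\lambda<\lambda_*$ throughout.

By Lemma \ref{LA2}, a solution satisfying \eqref{B} exists for a short time. Suppose that the supremum of the admissible times $t_b$ were less than $T$. Up to that supremum, $\Hb$ is bounded above and below by \eqref{Hlaw}, and $r$ is bounded below. By \eqref{Sob}, the functions $U,\phi,E,E^{-1}$ are bounded together with their first spatial derivatives. Lemma \ref{LA2} extends the solution to the supremum, where \eqref{B} holds strictly, and then beyond it. This is a contradiction, so the solution exists up to $T$.

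Part a) of the theorem follows from Lemma \ref{L1}. Indeed, $\Hb\ge1/K$ and $n\le2N$ before $t_2$, so $t_2\le CN<T$. Part b) follows from \eqref{X}, \eqref{Sob}, \eqref{grad}, \eqref{shear} and \eqref{lam}. If $T=\infty$, then $n\to\infty$. Thus $\rho\to0$ by (III), and $f_1\to0$ by \eqref{fi} and \eqref{shear}. This gives c).
\end{proof}

\section{Comparison with the homogeneous solution -- proof of Theorem \ref{T2}}\label{sSU}
All quantities are evaluated at $x=0$, and we drop the bars. Put
\[
u=\phi-\phi^\circ,\qquad v=\dot u,\qquad w=H-H^\circ,\qquad d=\frac{|v|+\nu|u|+|w|}{H},\qquad \mathfrak m=\delta\max_{[t_*,t_f]}\mu^2 .
\]
By \eqref{X}, \eqref{fi} and \eqref{shear}, we have $|f_i|\le C\mathfrak m$. Since $\mu\le Ca^\eta\lambda$, we also have $\mathfrak m\,a(t_f)^{2\eta}\le C\delta\Theta$.

As long as $d\le1$, write $\mathcal R$ for any term bounded by $C(d^2+\mathfrak m)H^2$. Subtract \eqref{FLRW}, and its consequence $\dot H^\circ=-\frac12(\dot\phi^\circ)^2$, from \eqref{ode}. By \eqref{Vb},
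\[
\dot v=-3Hv-3\pi w-V''(\phi)u+\mathcal R,\qquad \dot w=-\pi v+\mathcal R,\qquad 6Hw=\pi v+V'(\phi)u+\mathcal R .
\]
For $J=w+\frac12\pi u$, these equations give
\[
\dot J=-3HJ+\mathcal R,\qquad \dot v=-3Hv+\big(\tfrac32\pi^2-V''(\phi)\big)u-3\pi J+\mathcal R .
\]
At $t_*$ we have $u=v=0$ and $|J|\le C\mathfrak mH$. Put $n_*=n(t_*)$. By \eqref{Hlaw},
\[
|J|/H\le C\mathfrak m+C\int_{n_*}^ne^{-(n-m)}d^2\,dm.
\]
Lemma \ref{L2} then yields
\[
d\le C\mathfrak m\,e^{\eta(n-n_*)/4}+C\int_{n_*}^ne^{\eta(n-m)/4}d^2\,dm .
\]
The first term is at most $C\delta$. For small $\delta$, a continuity argument gives $d\le2C\mathfrak m\,e^{\eta(n-n_*)/4}$ on $[t_*,t_f]$. Consequently $d$, $\int|w|\,dt$ and $\int|\sigma|\,dt$ are all at most $C\delta\Theta$. This proves both estimates, because $\pa_th=2(H^\circ+w)h+2\sigma$ as tensors.

If $\beta N\le n(t_*)<n(t_f)\le4N$, then \eqref{lam} gives $\Theta\le e^{16\eta N-26\eta N}=e^{-\beta N/10}$. \qed

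\section{Completeness, sharpness and large data -- proofs of Theorem \ref{T3} and Corollary \ref{Cor}}
\begin{proof}[Proof of Theorem \ref{T3} a)]
Let $[0,T_*)\times\Sigma$ be the maximal slab on which a smooth solution in Gaussian form exists. By uniqueness, it agrees near each normal geodesic with the solution of Theorem \ref{T1}. If $T_*$ were finite, the solution would extend smoothly to $t=T_*$ by compactness of $\Sigma$, and then further by local existence. Hence $T_*=\infty$.

By \eqref{shear}, $k$ is positive definite everywhere. Along a future directed causal geodesic with affine parameter $\varsigma$,
\[
\frac{d^2t}{d\varsigma^2}=-k\Big(\frac{dx}{d\varsigma},\frac{dx}{d\varsigma}\Big)\le0,\qquad \Big|\frac{dx}{d\varsigma}\Big|_h\le\frac{dt}{d\varsigma}.
\]
On bounded parameter intervals its tangent thus stays in a compact set, so the geodesic is future complete. Our solution embeds in the maximal globally hyperbolic development \cite{CBG}. Every inextendible causal geodesic of that development crosses $\Sigma$, and is therefore future complete.
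\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} b)]
Let $h$ be round, with sectional curvature $\delta_1H_0^2$. Take $k=H_0h$, $\phi=\phi_0$ and $\pi=0$, where $3(1+\delta_1)H_0^2=V(\phi_0)$. The constraints hold, and in stereographic coordinates $H_0^2h=(1+\delta_1|x|^2/4)^{-2}I$. Fix $\delta_1>0$ so small that this is a patch both for the given $s,\delta$ and for those of Theorem \ref{T1}. Constants $C$ may now depend on $\delta_1$.

The solution is a closed FLRW spacetime, with
\begin{equation}\label{closed}
3H^2=\rho+\Lambda-3\delta_1H_0^2a^{-2},\qquad \dot H=-H^2+\tfrac13(\Lambda+W-\pi^2),\qquad \dot\rho=-3H\pi^2 .
\end{equation}
By Theorem \ref{T1} and Lemma \ref{L1}, it reaches $\rho=\kappa^2$, with $|\phi|<1$, at a time $t_2\le CN$ for which $a(t_2)\le e^{(1+\eta)N}$. Let $\mathcal I$ be the maximal interval starting at $t_2$ on which $H\ge0$ and $\rho\ge20\Lambda$. On $\mathcal I$ we have $\rho\le\kappa^2$ and $\phi^2+\pi^2+H^2+|\dot H|=O(\rho)$.

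The function $P=H+\frac14\phi\pi$ satisfies $P=O(\sqrt\rho)$ and
\begin{equation}\label{P}
\dot P=-H^2+\tfrac13\Lambda-\tfrac16\rho+O(\rho^{3/2})\le-\tfrac18\rho .
\end{equation}
Hence $\int_{\mathcal I}\rho\,dt\le C$. For $\mathcal G$ as in \eqref{G} we now have $\dot{\mathcal G}=-3H\rho+O(H\rho^{3/2}+\rho^2)$. Therefore $\frac d{dt}\log\mathcal G\le-(3-\eta)H+C\rho$. Together with \eqref{closed}, this gives
\[
C^{-1}a^{-2}\le\rho\le C\big(a/a(t_2)\big)^{-(3-\eta)}\quad\text{on }\mathcal I .
\]
It follows that $a\le Ce^{(3+6\eta)N}$, and so $\rho\ge q^2$ with $q=C^{-1}e^{-(3+6\eta)N}$. For large $N$ we have $q^2>20\Lambda$. Thus $\mathcal I$ can end only because $H$ becomes negative.

By \eqref{P}, $\dot P\le-C^{-1}(P^2+q^2)$. Integrating the derivative of $\arctan(P/q)$ shows that $\mathcal I$ has length at most $C/q$. Finally, $t_2+C/q<e^{(3+\beta)N}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
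The pair $(H_*^2g,\phi-\phi_*)$ solves \eqref{ES} with the potential $V(\phi_*+\cdot)/H_*^2$. By (W2), the derivative of this potential tends to zero in $C^\infty_{\rm loc}$ as $\phi_*\to\infty$, uniformly in $\Lambda$. The system formed by \eqref{SH}, $\pa_t\phi=\pi$ and $\pa_tE=-kE$ therefore differs from that of the fixed solution by an arbitrarily small smooth term.

Apply the energy estimate of order $s+2$ to the difference of the two solutions on the given compact cone. By Gronwall's inequality, the difference stays as small as we wish if $\delta'$ is small. In particular the region remains a cone, and Lemma \ref{LA2} continues the solution to its top. The patch condition is invariant under the rescaling, so the top slice contains an $(R,s,\delta)$-patch. Its central field value differs from $\phi_*$ by a bounded amount, so $N\ge N_0$.
\end{proof}

\appendix
\section{The symmetric hyperbolic form and local existence}
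\begin{lemma}\label{LA1}
Every solution of \eqref{ES} in Gaussian form satisfies \eqref{SH}.
\end{lemma}
\begin{proof}
We write $Q$ for any constant-coefficient quadratic expression in $U$, and put $\gamma_{ijl}=h(D_{e_i}e_j,e_l)$. The frame is parallel along $\pa_t$, and $[\pa_t,e_i]=-k_{ij}e_j$. Hence the curvature tensor of $g$ satisfies
\[
g(\mathrm{Rm}(\pa_t,e_i)e_j,e_l)=\pa_t\gamma_{ijl}+k_{iq}\gamma_{qjl}.
\]
By pair symmetry and the Codazzi equation, this also equals $D_jk_{li}-D_lk_{ji}$. Thus $\pa_t\omega_{il}=B_{li}+Q$, where $B_{il}=\epsilon_{ijq}D_jk_{ql}$. The second constraint in \eqref{con} says that $\epsilon_{qli}B_{li}=\pi p_q$, so $B_{li}=B_{il}+Q$.

The Einstein tensor of $h$ is $\Ric_h-\frac12\Scal_hI$, and its components are $\epsilon_{ijq}e_j\omega_{ql}+Q$. Insert this in the equation for $k$ in \eqref{ADM}. The first constraint gives $\frac12\Scal_h=V+Q$, so the potential cancels. Altogether,
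\begin{align*}
\pa_tk_{il}&=-\epsilon_{ijq}e_j\omega_{ql}+Q, & \pa_t\omega_{il}&=\epsilon_{ijq}e_jk_{ql}+Q,\\
\pa_t\pi&=e_ip_i-V'(\phi)+Q, & \pa_tp_i&=e_i\pi+Q .
\end{align*}
The principal part consists of three copies of the Maxwell system and one of the acoustic system. It is symmetric, and its symbol has norm $|\xi|$.
\end{proof}

\begin{lemma}\label{LA2}
\emph{(i)} A smooth solution in Gaussian form on a cone is determined by its data.

\emph{(ii)} Let smooth data on $B_{r_0}$ satisfy the constraints, and let $c$ exceed their coordinate speed of light. Then there is a smooth solution in Gaussian form on $\{|x|\le r_0-ct\}$ for small $t\ge0$.

\emph{(iii)} Let a smooth solution exist on $\{0\le t<t_0,\ |x|\le r(t)\}$, where $t_0<\infty$, $\inf r>0$, and each truncation is a cone. If $U,\phi,E,E^{-1}$ and their first spatial derivatives are bounded, then the solution extends smoothly to $t=t_0$.
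\end{lemma}
\begin{proof}
These facts are standard; see \cite{RinBook}. Part (i) follows from the $L^2$ estimate for the difference of two solutions of the system formed by \eqref{SH}, $\pa_t\phi=\pi$ and $\pa_tE=-kE$.

For (iii), apply the energy estimate of any order to the same system. The boundary term is nonpositive. By Moser's inequalities, the remaining terms are bounded by a constant times one plus the energy. So all spatial derivatives stay bounded, and by the equations so do all time derivatives.

For (ii), extend the data smoothly beyond $B_{r_0}$, without imposing the constraints there. Solve the reduced equations in wave coordinates, with the gauge condition imposed at $t=0$. The gauge vector solves a linear homogeneous wave equation. Its Cauchy data vanish on $B_{r_0}$ because the constraints hold there. Hence \eqref{ES} holds in the domain of dependence of $B_{r_0}$. Now pass to Gaussian coordinates near $t=0$.
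\end{proof}
A solution obtained from (ii) at a later time joins the earlier one smoothly, since the equations determine all time derivatives on the common slice.

\end{document}
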